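\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{ass}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

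\title{Convergence Rates for Degenerate Diffusions with\\ Algebraic Coefficients via H\"ormander's Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider diffusions that preserve a Gibbs measure and whose energy and coefficients are algebraic functions, possibly singular. We prove that H\"ormander's bracket condition by itself implies a rate of convergence to equilibrium. If it holds everywhere, the rate is at least stretched exponential. If it holds at a single point, there are finitely many ergodic components, and the rate on each is at least polynomial. Both types of rate are optimal in this class. We assume no ellipticity in the velocities, no Hessian bound, no Poincar\'e inequality and no Lyapunov function, and we show that the Kolmogorov operator is always essentially m-dissipative. As applications, a trapped Lennard-Jones or Coulomb gas in which only one particle is thermostatted equilibrates at a stretched exponential rate, and the Nos\'e--Hoover--Langevin thermostat mixes at a polynomial rate for generic confining polynomial potentials.
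\end{abstract}

{\small\noindent\textbf{Keywords:} Weak hypocoercivity, H\"ormander's condition, convergence rate, degenerate multiplicative noise, singular potentials, essential m-dissipativity}

\section{Introduction and main results}

Villani's theory of hypocoercivity \cite{Vil} and its $L^2$ version \cite{DMS,GS} turn a Poincar\'e inequality into exponential convergence for degenerate diffusions. Grothaus and Wang \cite{GW} used the weak Poincar\'e inequalities of R\"ockner and Wang \cite{RW} instead and obtained subexponential rates. Bertram and Grothaus \cite{BG} extended this to multiplicative noise, and Brigati, Stoltz, Wang and Wang \cite{BSWW} improved the exponents. In these works on subexponential rates the Hessian of the potential is controlled, and the noise acts on all velocities, so that no long commutators are needed. The results \cite{CG,HeM,BGH} on singular potentials also thermostat every particle.

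Less is known when the noise is more degenerate. Suitably connected networks of oscillators converge exponentially if the couplings have a common degree that is at least the degree of the pinning \cite{EH,CEHR}. Without such a condition the spectral gap can be lost, even at equilibrium \cite{HM}. The subexponential upper bounds that we know of in the literature on this regime rest on Lyapunov functions built for one model at a time, such as chains of three or four rotors \cite{CEP,CE}. We show that at equilibrium no such construction is needed, whatever the rank of the noise and the length of the commutators.

Let $E\subset\R^d$ be open, connected and semialgebraic, and let $\mu=\e^{-H}\dd x$. For a vector field $X$ put $\dv_\mu X=\dv X-XH$. We study the Stratonovich equation
\begin{equation}\label{eq:sde}
 \dd x_t=\Big(X_0+\sum_{j=1}^r(\dv_\mu X_j)X_j\Big)(x_t)\,\dd t+\sqrt2\sum_{j=1}^rX_j(x_t)\circ\dd B^j_t .
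\end{equation}
Its Kolmogorov operator is
\begin{equation}\label{eq:L}
 L=X_0+\sum_{j=1}^r\big(X_j^2+(\dv_\mu X_j)X_j\big)=X_0-\sum_{j=1}^rX_j^*X_j ,
\end{equation}
with adjoints taken in $L^2(\mu)$. The operator of \cite{BG} is the case $H=\Phi(x)+\Psi(y)$, $X_0=Q\nabla\Psi\cdot\nabla_x-Q^*\nabla\Phi\cdot\nabla_y$, where $X_1,\dots,X_r$ are the columns of a bounded, uniformly invertible matrix $\sigma(y)$.

A \emph{Nash function} is a real analytic function with semialgebraic graph. Polynomials, rational functions without poles in $E$, and rational powers of positive Nash functions are examples. In particular, Lennard-Jones and Riesz energies with rational exponents are Nash functions on the set of configurations without collisions. Our conditions are the following.

\begin{ass}[H]
$H$ is a Nash function on $E$, and the sets $\{H\le h\}$ are compact.
\end{ass}
\begin{ass}[X1]
The coefficients of $X_0,\dots,X_r$ are Nash functions on $E$.
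\end{ass}
\begin{ass}[X2]
$\dv_\mu X_0=0$.
\end{ass}

By (H) the measure $\mu$ is finite (see Section~\ref{sec:prelim}), and we normalize it by adding a constant to $H$. We write $\|\cdot\|$ for the norm of $L^2(\mu)$, $\Var f=\mu(f^2)-\mu(f)^2$, and $\|f\|_\osc=\operatorname{ess\,sup}f-\operatorname{ess\,inf}f$.

\begin{thm}\label{thm:mdiss}
Assume (H), (X1) and (X2). Then $(L,C_c^\infty(E))$ is essentially m-dissipative on $L^2(\mu)$. The semigroup $(T_t)_{t\ge0}$ generated by its closure is Markovian and leaves $\mu$ invariant.
\end{thm}

A \emph{bracket} of length $l$ is a vector field $[X_{i_1},[X_{i_2},\dots[X_{i_{l-1}},X_{i_l}]\dots]]$ with $i_1,\dots,i_{l-1}\ge0$ and $i_l\ge1$. The brackets span a Lie algebra $\g$. The set on which H\"ormander's parabolic condition fails is
\[
 \cZ=\{x\in E:\ \g(x)\neq\R^d\}.
\]
Our main result needs no further hypothesis on the dynamics.

\begin{thm}\label{thm:main}
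Assume (H), (X1) and (X2).
\begin{enumerate}[(a)]
\item If $\cZ=\emptyset$, there are $C,c,\kappa>0$ such that
\begin{equation}\label{eq:stretched}
 \Var(T_tf)\le C\exp(-ct^\kappa)\,\|f\|_\osc^2,\qquad t\ge0,\ f\in L^\infty(\mu).
\end{equation}
\item If $\cZ\ne E$, then $\mu(\cZ)=0$, and $E\setminus\cZ$ has finitely many connected components $E_1,\dots,E_J$. Each of them is invariant, and there are $C,\kappa>0$ such that
\begin{equation}\label{eq:poly}
 \Big\|T_tf-\sum_{i=1}^J\mu(f\,|\,E_i)\one_{E_i}\Big\|^2\le C(1+t)^{-\kappa}\|f\|_\osc^2,\qquad t\ge0,\ f\in L^\infty(\mu).
\end{equation}
\end{enumerate}
\end{thm}

\begin{remark}
\begin{enumerate}
\item Neither type of rate can be improved, and $\kappa$ may be arbitrarily small. If $X_0=0$, the spectral theorem and Jensen's inequality give
\[
 \Var(T_tf)\ge\Var(f)\exp\Big(-2t\sum_j\|X_jf\|^2/\Var f\Big).
\]
For $H=x^2$ and $X_1=(1+x^2)^{-n}\partial_x$ on $\R$, a bump function on $[R,R+1/R]$ with $t=R^{4n}$ gives the lower bound $\exp(-Ct^{1/(2n)})$. For $H=|x|^2$ and $X_j=|x|^{2n}\partial_j$ on $\R^2$ we have $\cZ=\{0\}$, and a bump function of radius $\eps$ at the origin with $t=\eps^{2-4n}$ gives the lower bound $ct^{-1/(2n-1)}$.

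\item In case (a), solutions of \eqref{eq:sde} converge in total variation from every initial point (Proposition~\ref{prop:sde}). Section~\ref{sec:appl} applies the theorem to singular gases with one thermostatted particle, to thermostats of rank one, and to oscillator networks with arbitrary degrees.

\item State spaces with circles or spheres as factors are included. Identify $S^{n-1}\times(0,\infty)$ with $\R^n\setminus\{0\}$, add $s+1/s$ to $H$, where $s$ is the radius, and add the noise field $\partial_s$. The radius then moves independently of the original system.

\item Theorem~\ref{thm:main} is deduced from Theorem~\ref{thm:abstract}, which does not require algebraic coefficients and also allows heavy tails.

\item We do not determine the best $\kappa$. For the models treated in \cite{GW,BG,BSWW}, those papers give better exponents than our proof. We also need to know the invariant measure, so heat baths at different temperatures are not covered.
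\end{enumerate}
\end{remark}

The proof rests on the observation that every loss may be polynomial in the energy, because the tails of $\mu$ are exponential in the energy. We prove a space-time Poincar\'e inequality on small balls with polynomial constants, and we chain the balls along paths on which the energy essentially does not increase. Real algebraic geometry then supplies all the polynomial bounds and the paths.

Several ingredients are borrowed. The subelliptic estimate is Kohn's \cite{Kohn}. It was used with polynomial weights by Eckmann and Hairer \cite{EH}. Space-time Poincar\'e inequalities based on negative Sobolev norms come from \cite{AAMN}, see also \cite{BSWW}. Bedrossian and Liss \cite{BL} combined uniform H\"ormander estimates with a weak Poincar\'e inequality to study small noise. The chaining is the method of canonical paths \cite{DS}.

\section{Essential m-dissipativity of the operator $L$}

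\subsection{Preliminaries}\label{sec:prelim}

We use the following facts, see \cite[Chapters 2, 8 and 9]{BCR}.
\begin{enumerate}[(S1)]
\item Sets and functions defined from semialgebraic ones by first-order formulas are semialgebraic. In particular, derivatives of Nash functions are Nash. A semialgebraic set has finitely many connected components, and they are semialgebraic. A semialgebraic function of one variable grows at most polynomially at infinity.
\item (Hardt's theorem.) Let $\phi:S\to\R^m$ be continuous and semialgebraic. Then $\R^m$ has a finite semialgebraic partition such that, for each piece $T$, there is a semialgebraic homeomorphism from $\phi^{-1}(T)$ onto a product $T\times S_T$ whose first component is $\phi$.
\item The ring of Nash functions on $E$ is Noetherian.
\end{enumerate}

\begin{lem}\label{lem:growth}
Let $\rho:U\to[2,\infty)$ be a continuous semialgebraic function with compact sublevel sets. Then every locally bounded semialgebraic function $g$ on $U$ satisfies $|g|\le\rho^K$ for some $K$.
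\end{lem}
\begin{proof}
The function $\Lambda\mapsto\sup\{|g(x)|:\rho(x)\le\Lambda\}$ is finite, non-decreasing and semialgebraic. By (S1) it is at most $\Lambda^K$ for all $\Lambda\ge2$, if $K$ is large.
\end{proof}

Put $\rho_0=2+H-\min H$. By the lemma $|x|\le\rho_0^K$, so the volume of $\{\rho_0\le\Lambda\}$ grows polynomially. Hence $\mu$ is finite,
\begin{equation}\label{eq:tail0}
 \mu(\rho_0>\Lambda)\le C\e^{-\Lambda/2},
\end{equation}
and every Nash function on $E$ lies in $L^p(\mu)$ for all $p<\infty$.

Let $\Psi^m$ denote the pseudodifferential operators on $\R^n$ with symbols in $S^m_{1,0}$. They map $H^{\sigma+m}$ to $H^\sigma$, the class $\Psi^m$ is stable under adjoints, $\Psi^m\Psi^{m'}\subset\Psi^{m+m'}$, and $[\Psi^m,\Psi^{m'}]\subset\Psi^{m+m'-1}$. In each of these statements, a given norm or seminorm of the result is bounded in terms of finitely many seminorms of the data \cite[Section 18.1]{Hor3}. For an operator $P=Y_0+\sum_{j=1}^rY_j^2$ built from vector fields, and any operator $R$,
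\begin{equation}\label{eq:comm}
 [P,R]=[Y_0,R]+\sum_{j=1}^r\big(2[Y_j,R]Y_j+[Y_j,[Y_j,R]]\big).
\end{equation}

\begin{lem}[Friedrichs]\label{lem:fried}
Let $Y_0,\dots,Y_r$ be smooth, and let $v\in L^2$ have compact support. Suppose that $Y_1v,\dots,Y_rv$ and $Pv$ lie in $L^2$. Then the mollifications $v_\eta$ satisfy $v_\eta\to v$ and $Pv_\eta\to Pv$ in $L^2$.
\end{lem}
\begin{proof}
We may assume that the $Y_j$ have compact support. The mollifiers $M_\eta$ are bounded in $\Psi^0$, hence so are $[Y_j,M_\eta]$ and $[Y_j,[Y_j,M_\eta]]$. These commutators tend to zero on $C_c^\infty$, and therefore strongly on $L^2$. Now use \eqref{eq:comm} with $R=M_\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mdiss}}

By (X2), $L$ is dissipative on $C_c^\infty(E)$. Its closure $(\overline L,D(\overline L))$ satisfies
\begin{equation}\label{eq:form}
 (-\overline Lv,v)=\sum_{j=1}^r\|X_jv\|^2,\qquad v\in D(\overline L).
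\end{equation}

\begin{lem}\label{lem:domain}
Let $u\in L^\infty(\mu)$, and suppose that the distributions $X_1u,\dots,X_ru$ and $Lu$ lie in $L^2(\mu)$. Then $u\in D(\overline L)$ and $\overline Lu=Lu$.
\end{lem}
\begin{proof}
For $\zeta\in C_c^\infty(E)$ we have
\begin{equation}\label{eq:leibniz}
 L(\zeta u)=\zeta Lu+uL\zeta+2\sum_{j\ge1}(X_j\zeta)(X_ju).
\end{equation}
So $\zeta u\in D(\overline L)$ by Lemma~\ref{lem:fried}. Insert $v=\zeta u$ in \eqref{eq:form}. Since $u$ is bounded, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cacc}
 \sum_{j\ge1}\|\zeta X_ju\|\le C_u\Big(\|\zeta\|_{L^4(\mu)}+\|L\zeta\|+\sum_{j\ge1}\|X_j\zeta\|\Big).
\end{equation}
Let $\chi_n=\chi(\rho_0/n)$, where $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Every word of positive length in $X_0,\dots,X_r,L$, applied to $\chi_n$, is bounded by a fixed Nash function times $\one_{\{\rho_0\ge n\}}$. It therefore tends to zero in $L^4(\mu)$. By \eqref{eq:cacc} with $\zeta=X_j\chi_n$, we get $(X_j\chi_n)(X_ju)\to0$ in $L^2(\mu)$. Now \eqref{eq:leibniz} shows that $L(\chi_nu)\to Lu$.
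\end{proof}

We construct the resolvent by exhaustion, as in \cite{Sta}. Let $\lambda>0$ and $f\in L^\infty(\mu)$. By the Lax--Milgram lemma there is $u_n\in H_0^1(\{\rho_0<n\})$ with
\begin{equation}\label{eq:approx}
 \lambda(u_n,\varphi)+\sum_{j\ge1}(X_ju_n,X_j\varphi)+\tfrac1n(\nabla u_n,\nabla\varphi)-(X_0u_n,\varphi)=(f,\varphi)
\end{equation}
for all $\varphi$ in the same space. Testing with $u_n$ shows that $\|\lambda u_n\|\le\|f\|$, and that $X_ju_n$ for $j\ge1$ and $n^{-1/2}\nabla u_n$ are bounded in $L^2(\mu)$. Testing with $(\pm u_n-\|f\|_\infty/\lambda)^+$ and with $u_n^-$ shows that $\|\lambda u_n\|_\infty\le\|f\|_\infty$, and that $u_n\ge0$ if $f\ge0$.

A weak limit point $u$ solves $(\lambda-L)u=f$ and satisfies the hypotheses of Lemma~\ref{lem:domain}. Thus $\lambda-\overline L$ has dense range, and $\lambda(\lambda-\overline L)^{-1}$ is sub-Markovian. Lemma~\ref{lem:domain} also gives $\overline L1=0$, so $T_t1=1$. Finally $\mu(L\varphi)=0$ on the core, so $\mu$ is invariant. \qed

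\medskip
For later use, note that $u(t)=T_tf$ solves $\partial_tu=Lu$ in the sense of distributions, and that
\begin{equation}\label{eq:energy}
 2\int_0^t\sum_{j\ge1}\|X_ju(s)\|^2\,\dd s=\|f\|^2-\|T_tf\|^2 .
\end{equation}
For $f\in D(\overline L)$ this follows from \eqref{eq:form}, and it extends to $L^2(\mu)$ by density.

\section{A weak hypocoercivity framework for iterated brackets}\label{sec:framework}

In this section $U\subset\R^d$ is open, $\mu=\e^{-H}\dd x$ is a probability measure on $U$, and $H,X_0,\dots,X_r$ are merely smooth. The operator $L$ is given by \eqref{eq:L}. We fix a continuous function $\rho:U\to[2,\infty)$, which measures how far a point is from the well-behaved part of the state space, and a constant $K\ge1$.

\begin{ass}[WH1]
$(T_t)_{t\ge0}$ is a Markovian semigroup on $L^2(\mu)$ with invariant measure $\mu$. For $f\in L^\infty(\mu)$, the function $u(t)=T_tf$ solves $\partial_tu=Lu$ in the sense of distributions and satisfies \eqref{eq:energy}.
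\end{ass}
\begin{ass}[WH2]
For each $x\in U$ we have $|x|\le\rho(x)^K$, the ball $B(x,\rho(x)^{-K})$ lies in $U$, and $\rho\le\rho(x)^K$ on this ball.
\end{ass}
\begin{ass}[WH3]
The coefficients of $\nabla H,X_0,\dots,X_r$, and each of their partial derivatives, are bounded by some power of $\rho$.
\end{ass}
\begin{ass}[WH4]
There is a finite family $\cY$ of brackets with $\sum_{Y\in\cY}(Y\cdot\xi)^2\ge\rho^{-K}|\xi|^2$ on $U$ for all $\xi\in\R^d$.
\end{ass}
\begin{ass}[WH5]
There is $x_0\in U$ such that each $x\in U$ can be joined to $x_0$ by a path on which $\rho\le\rho(x)^K$ and $H\le H(x)+K\log\rho(x)$.
\end{ass}

Under these conditions the semigroup satisfies a weak Poincar\'e inequality, and the rate is governed by the tail of $\rho$.

\begin{thm}\label{thm:abstract}
Assume (WH1)--(WH5). Then there is $M<\infty$ such that for all $\Lambda\ge2$ and $f\in L^\infty(\mu)$,
\begin{equation}\label{eq:wpi}
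 \Var(T_1f)\le\Lambda^M\big(\Var f-\Var(T_1f)\big)+2\mu(\rho>\Lambda)\|f\|_\osc^2 .
\end{equation}
Consequently, for all $t\ge0$,
\begin{equation}\label{eq:rate}
 \Var(T_tf)\le2\Big(\exp\Big(-\frac{t}{2\Lambda^M}\Big)+\mu(\rho>\Lambda)\Big)\|f\|_\osc^2 .
\end{equation}
\end{thm}

\subsection{A subelliptic estimate with polynomial constants}

We reproduce Kohn's argument \cite{Kohn}, see also \cite[Section 22.2]{Hor3}, because the dependence of the constant on the coefficients is essential. In this subsection $\|\cdot\|_\sigma$ is the norm of $H^\sigma(\R^n)$, and inner products and adjoints refer to Lebesgue measure.

\begin{lem}\label{lem:kohn}
Let $n,r,k\in\N$ and $s=4^{-k}$. There are $l\in\N$ and $C<\infty$ with the following property. Let $Y_0,\dots,Y_r$ be real, smooth, compactly supported vector fields on $\R^n$ with $C^l$ norms at most $A\ge1$, and let $P=Y_0+\sum_{j\ge1}Y_j^2$. If $Y=[Y_{i_1},\dots[Y_{i_{k'-1}},Y_{i_{k'}}]\dots]$ with $1\le k'\le k$ and arbitrary indices, then
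\[
 \|Yv\|_{s-1}\le CA^{2k}\big(\|Pv\|_0+\|v\|_0\big),\qquad v\in C_c^\infty(\R^n).
\]
\end{lem}
\begin{proof}
Replacing $Y_0$ by $Y_0/A^2$ and $Y_j$ by $Y_j/A$ for $j\ge1$, we may assume $A=1$. The calculus is used a bounded number of times below. So all constants depend only on $n,r,k$, provided that $l$ is large enough. Put $\cN=\|Pv\|_0+\|v\|_0$ and $J=(1-\Delta)^{1/2}$. Integration by parts gives, for Schwartz functions $w$,
\begin{equation}\label{eq:k1}
 \sum_{j\ge1}\|Y_jw\|_0^2\le C\big(|\langle Pw,w\rangle|+\|w\|_0^2\big).
\end{equation}
In particular $\|Y_jv\|_0\le C\cN$ for $j\ge1$.

\emph{Claim. If $w=Rv$ with $R\in\Psi^m$, $m\ge0$, and $\|w\|_m\le C\cN$, then $|\langle Y_iv,w\rangle|\le C\cN^2$ for $0\le i\le r$.}

For $i\ge1$ this is clear. By \eqref{eq:comm}, $Pw=RPv+\sum_{j\ge1}R_jY_jv+R_0v$ with $R_j\in\Psi^m$. Hence $\|Pw\|_{-m}\le C\cN$, and \eqref{eq:k1} gives $\|Y_jw\|_0\le C\cN$ for $j\ge1$. The case $i=0$ now follows from
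\[
 \langle Y_0v,w\rangle=\langle Pv,w\rangle-\sum_{j\ge1}\langle Y_jv,Y_j^*w\rangle .
\]

The claim with $w=J^{-1}Y_iv$ and $m=0$ gives $\|Y_iv\|_{-1/2}\le C\cN$ for all $i$. We proceed by induction on the length. Suppose that $\|Yv\|_{4\sigma-1}\le C\cN$ with $0<4\sigma\le1/2$. Let $Y'=[Y_i,Y]$ and $T=J^{2\sigma-2}Y'\in\Psi^{2\sigma-1}$. We have $Y_i^*T=-TY_i+T'$ and $Y^*T=-TY+T''$ with $T',T''\in\Psi^{2\sigma-1}$. Therefore
\[
 \|Y'v\|_{\sigma-1}^2=\langle Yv,Y_i^*Tv\rangle-\langle Y_iv,Y^*Tv\rangle
 =\langle Yv,T'v\rangle+\langle Y_iv,w\rangle,
\]
where $w=(T-T^*)Yv-T''v$. The first term is at most $C\|Yv\|_{2\sigma-1}\|v\|_0\le C\cN^2$. Moreover $w=Rv$ with $R\in\Psi^{2\sigma}$, and
\[
 \|w\|_{2\sigma}\le C\big(\|Yv\|_{4\sigma-1}+\|v\|_0\big)\le C\cN .
\]
So the claim applies to the second term, and $\|Y'v\|_{\sigma-1}\le C\cN$.
\end{proof}

\subsection{A local Poincar\'e inequality}

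Fix $\Lambda\ge2$. We write $a\lesssim b$ if $a\le\Lambda^{K_1}b$ with an exponent $K_1$ that depends only on the data in (WH2)--(WH5). Since $\Lambda\ge2$, this absorbs constants. Let
\[
 G=\{\rho\le\Lambda\},\qquad G'=\{\rho\le\Lambda^K\}.
\]
By (WH2) and (WH3) we can choose $\delta\le1$ with $1/\delta\lesssim1$ such that, for every $z\in G'$,
\begin{equation}\label{eq:ball}
 B(z,2\delta)\subset U,\qquad\text{and}\qquad \rho\le\Lambda^{K^2},\quad|H-H(z)|\le1\quad\text{on }B(z,2\delta).
\end{equation}
Put $Q_z=(\frac14,\frac34)\times B(z,\delta)$ and $Q_z'=(0,1)\times B(z,2\delta)$.

\begin{prop}\label{prop:local}
There is $M_0$, independent of $\Lambda$, such that the following holds for all $z\in G'$ and $\eps\in(0,1)$. Let $u$ solve $\partial_tu=Lu$ in $Q_z'$, with $u,X_1u,\dots,X_ru\in L^2(Q_z')$, and let $c_z$ be the Lebesgue average of $u$ over $Q_z$. Then
\[
 \int_{Q_z}|u-c_z|^2\,\dd t\,\dd\mu\le\eps\int_{Q_z'}u^2\,\dd t\,\dd\mu+\Big(\frac\Lambda\eps\Big)^{M_0}\int_{Q_z'}\sum_{j\ge1}|X_ju|^2\,\dd t\,\dd\mu .
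\]
\end{prop}
\begin{proof}
By \eqref{eq:ball} we may replace $\mu$ by Lebesgue measure. After a translation and a dilation we have $z=0$ and $\delta=1$, and we drop the index $z$. Any fixed number of derivatives of the coefficients is still $\lesssim1$. Let $a$ be the norm of $u$ and $b$ the norm of $(X_1u,\dots,X_ru)$ in $L^2(Q')$.

On $\R^{1+d}$ put $Y_0=X_0-\partial_t$ and $Y_j=X_j$ for $j\ge1$, and let $P=Y_0+\sum_{j\ge1}Y_j^2$. The equation reads
\[
 Pu=-\sum_{j\ge1}(\dv_\mu X_j)X_ju,\qquad\text{so}\qquad\|Pu\|_{L^2(Q')}\lesssim b .
\]
The coefficients do not depend on $t$, so the members of $\cY$ are also commutators of the $Y_j$. Let $k$ be their maximal length. Inverting the matrix $\sum_{Y\in\cY}Y\otimes Y$ by (WH4), and using $\partial_t=X_0-Y_0$, we can write each of the $1+d$ coordinate derivatives as
\begin{equation}\label{eq:span}
 \partial_i=\sum_{Y\in\cY\cup\{Y_0\}}\alpha_{i,Y}Y ,
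\end{equation}
where any fixed number of derivatives of the $\alpha_{i,Y}$ is $\lesssim1$.

\emph{Step 1: a small positive norm.} Let $\chi\in C_c^\infty(Q')$ equal $1$ on the $\frac18$-neighbourhood of $Q$, and put $v=\chi u$. Multiply the $Y_j$ and the $\alpha_{i,Y}$ by a second cutoff that equals $1$ near the support of $\chi$. The Leibniz rule gives $\|v\|_0+\|Pv\|_0\lesssim a+b$. By Lemma~\ref{lem:fried}, the estimate of Lemma~\ref{lem:kohn} applies to $v$. With \eqref{eq:span} it yields
\begin{equation}\label{eq:pos}
 \|v\|_s\lesssim a+b .
\end{equation}

\emph{Step 2: a negative norm without lower order term.} Each $Y$ in \eqref{eq:span} is a linear combination of words of length at most $k$ in $Y_0,\dots,Y_r$. The letter that acts first on $u$ produces either $Y_ju$ with $j\ge1$, or $Y_0u=Pu-\sum_{j\ge1}Y_j(Y_ju)$. Moving all other derivatives onto a test function, we obtain
\begin{equation}\label{eq:neg}
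 |\langle\partial_iu,\varphi\rangle|\lesssim b\,\|\varphi\|_{C^k},\qquad\varphi\in C_c^\infty(Q').
\end{equation}

\emph{Step 3: interpolation.} Let $u_\eta$ be the mollification of $u$ at scale $\eta\le\frac18$. On $Q$ it coincides with $v_\eta$. By \eqref{eq:pos} and \eqref{eq:neg},
\[
 \|u-u_\eta\|_{L^2(Q)}\lesssim\eta^s(a+b),\qquad\sup_Q|\nabla_{t,x}u_\eta|\lesssim\eta^{-k-d-1}b .
\]
Since $Q$ is convex and the average is the best constant approximation in $L^2(Q)$, we get
\[
 \|u-c_z\|_{L^2(Q)}\lesssim\eta^sa+\eta^{-k-d-1}b .
\]
Choose $\eta^{2s}=\eps\Lambda^{-K_2}$ with $K_2$ large enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:abstract}}

We may assume that $\mu(f)=0$, and that $G\ne\emptyset$, since otherwise \eqref{eq:wpi} is trivial. Then $x_0\in G'$. Let $u(t)=T_tf$ and $\cE=\Var f-\Var(T_1f)$.

Let $I$ be a maximal $\frac\delta2$-separated subset of $G'$. By (WH2) its cardinality satisfies $|I|\lesssim1$. The \emph{half-balls} $B(z,\frac\delta2)$ with $z\in I$ cover $G'$. Write $B_z=B(z,\delta)$. By Proposition~\ref{prop:local} and \eqref{eq:energy}, for every $z\in I$,
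\begin{equation}\label{eq:theta}
 \int_{Q_z}|u-c_z|^2\,\dd t\,\dd\mu\le\Theta:=\eps\Var f+(\Lambda/\eps)^{M_0}\cE .
\end{equation}
If the half-balls at $z$ and $z'$ meet, then $B_z\cap B_{z'}$ contains a ball of radius $\frac\delta2$. Together with \eqref{eq:ball} and \eqref{eq:theta} this gives
\begin{equation}\label{eq:adj}
 \mu(B_z)\,|c_z-c_{z'}|^2\le C\Theta .
\end{equation}

Fix $o\in I$ whose half-ball contains $x_0$. Let $z\in I$ be such that its half-ball contains a point $x\in G$. The path from $x$ to $x_0$ given by (WH5) lies in $G'$. So there is a chain $z=z_0,z_1,\dots,z_m=o$ with $m\le|I|$, in which consecutive half-balls meet and every half-ball meets the path. On the path we have $H\le H(x)+K\log\Lambda$. By \eqref{eq:ball}, it follows that
\[
 \mu(B_z)\le\e^4\Lambda^K\mu(B_{z_i}),\qquad0\le i\le m.
\]
This is the point at which the exponential variation of the density is avoided. Applying \eqref{eq:adj} along the chain, we obtain
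\[
 \mu(B_z)\,|c_z-c_o|^2\le C\Lambda^K|I|^2\,\Theta .
\]
We combine this with \eqref{eq:theta} and sum over all such $z$. The result is
\[
 \int_{1/4}^{3/4}\int_G|u-c_o|^2\,\dd\mu\,\dd t\le\Lambda^{K_3}\Theta,
\]
with $K_3$ independent of $\Lambda$, $\eps$ and $f$. Outside $G$ we use $|u-c_o|\le\|f\|_\osc$, which holds because $T_t$ is Markovian. Since $t\mapsto\Var(T_tf)$ is non-increasing,
\[
 \tfrac12\Var(T_1f)\le\Lambda^{K_3}\Theta+\tfrac12\mu(\rho>\Lambda)\|f\|_\osc^2 .
\]
Take $\eps=\frac14\Lambda^{-K_3}$ and write $\Var f=\Var(T_1f)+\cE$. After absorbing $\frac14\Var(T_1f)$ on the left, we obtain \eqref{eq:wpi}.

Finally let $\beta=2\mu(\rho>\Lambda)\|f\|_\osc^2$. Since $\|T_nf\|_\osc\le\|f\|_\osc$, inequality \eqref{eq:wpi} applied to $T_nf$ gives
\[
 \Var(T_{n+1}f)-\beta\le(1+\Lambda^{-M})^{-1}\big(\Var(T_nf)-\beta\big).
\]
Iteration and monotonicity in $t$ give \eqref{eq:rate}. \qed

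\section{Weak hypocoercivity for algebraic diffusions}

We return to the setting of Theorem~\ref{thm:main} and assume $\cZ\ne E$. We first describe the degenerate set. The argument for its invariance is classical, see \cite{Nag}.

\begin{lem}\label{lem:Z}
There is a finite family $\cY$ of brackets such that $\Gamma=\det\sum_{Y\in\cY}Y\otimes Y$ vanishes exactly on $\cZ$. The set $\cZ$ is $\mu$-null and invariant under the local flows of $X_0,\dots,X_r$. The set $E\setminus\cZ$ has finitely many components $E_i$, and multiplication by $\one_{E_i}$ commutes with $T_t$.
\end{lem}
\begin{proof}
Let $\Gamma_k\ge0$ be the determinant formed with all brackets of length at most $k$. The zero sets of the $\Gamma_k$ decrease to $\cZ$. By (S3), the ideal generated by all $\Gamma_k$ is generated by finitely many of them. Hence $\cZ=\{\Gamma_k=0\}$ for some $k$. Since $\Gamma=\Gamma_k$ is analytic and not identically zero, $\cZ$ is a null set. By (S1) its complement has finitely many components.

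Let $\phi_s$ be the local flow of one of the fields $X=X_j$, $j\ge0$. Let $x\in\cZ$, and let $\xi\ne0$ annihilate $\g(x)$. For a bracket $Y$, the function $s\mapsto\xi\cdot(\phi_s^*Y)(x)$ is analytic. Its derivatives at $0$ are $\xi\cdot(\operatorname{ad}_X^lY)(x)=0$, so it vanishes identically. Thus $\phi_s(x)\in\cZ$.

It follows that the local flows preserve each $E_i$, so $X_j\one_{E_i}=0$ in the sense of distributions on $E$. For $\varphi\in C_c^\infty(E)$, Lemma~\ref{lem:domain} now gives $\one_{E_i}\varphi\in D(\overline L)$ and $\overline L(\one_{E_i}\varphi)=\one_{E_i}L\varphi$. Since $C_c^\infty(E)$ is a core, $\one_{E_i}$ commutes with the resolvent, and hence with $T_t$.
\end{proof}

Fix a component $U=E_i$, equip it with the normalized restriction of $\mu$, and set
\[
 \rho=\rho_0+1/\Gamma .
\]
This is a continuous semialgebraic function on $U$ with compact sublevel sets. So Lemma~\ref{lem:growth} applies to it.

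\begin{lem}\label{lem:verify}
Conditions (WH1)--(WH5) hold on $U$.
\end{lem}
\begin{proof}
Condition (WH1) follows from Theorem~\ref{thm:mdiss}, \eqref{eq:energy} and Lemma~\ref{lem:Z}. Let $\delta(x)=\min\{1,\frac12\dist(x,\R^d\setminus U)\}$. The following functions are semialgebraic and locally bounded on $U$:
\begin{itemize}
\item $|x|$, $1/\delta(x)$, and the supremum of $\rho$ over $B(x,\delta(x))$;
\item all derivatives of $H$ and of the coefficients;
\item the inverse of the smallest eigenvalue of $\sum_{Y\in\cY}Y\otimes Y$.
\end{itemize}
Hence Lemma~\ref{lem:growth} gives (WH2), (WH3) and (WH4).

For (WH5), apply (S2) to $H:U\to\R$. There is $h_0>\min H$ such that $U\cap\{H>h_0\}$ is homeomorphic to a product $(h_0,\infty)\times S$, with $H$ as first coordinate. Put $h_1=h_0+1$. Lowering the first coordinate to $h_1$ defines a retraction of $U$ onto $U\cap\{H\le h_1\}$, along paths on which $H$ decreases. Since $U$ is path-connected, so is $U\cap\{H\le h_1\}$. Fix a point $x_0$ in this set and put $C_0=h_1-\min H+1$. Then every $x\in U$ is joined to $x_0$ by a path in $U$ on which $H<H(x)+C_0$.

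Let $\ell(x)$ be the infimum of all $\Lambda$ for which $x$ and $x_0$ lie in the same component of the open set
\[
 U_{x,\Lambda}=\{y\in U:\ H(y)<H(x)+C_0,\ \rho(y)<\Lambda\}.
\]
We have just seen that $\ell$ is finite. It is locally bounded, because a path for $x$, extended by a short segment, serves for all nearby points. It is also semialgebraic. Indeed, apply (S2) to the projection $(x,\Lambda,y)\mapsto(x,\Lambda)$ on the set $\{y\in U_{x,\Lambda}\}$. Over each piece of the partition, the components of $U_{x,\Lambda}$ correspond to the finitely many components of one fixed fibre. So lying in the same component is a semialgebraic relation.

Lemma~\ref{lem:growth} now gives $\ell+1\le\rho^K$. Enlarging $K$ so that $C_0\le K\log2$, we obtain (WH5).
\end{proof}

It remains to estimate the tail of $\rho$.

\begin{lem}\label{lem:tail}
There are $C,a>0$ with $\mu(\rho>\Lambda)\le C\Lambda^{-a}$. If $\cZ=\emptyset$, there are $C,c,a>0$ with $\mu(\rho>\Lambda)\le C\exp(-c\Lambda^a)$.
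\end{lem}
\begin{proof}
If $\cZ=\emptyset$, then $\rho\le\rho_0^K$ by Lemma~\ref{lem:growth}, and \eqref{eq:tail0} gives the claim.

In general, the graph of $\Gamma$ has dimension $d$ in $\R^{d+1}$. So $\sum_{i=0}^na_i(x)\Gamma(x)^i=0$ on $E$ with polynomials $a_i$ that are not all zero. Dividing by a power of $\Gamma$, we may assume $a_0\not\equiv0$. For $\eps\le1\le R$ it follows that $|a_0|\le C\eps R^K$ on $\{\Gamma\le\eps,\ |x|\le R\}$.

We use the Remez inequality of Brudnyi and Ganzburg \cite{BrG}. It states that a polynomial $a_0\not\equiv0$ of degree at most $m\ge1$ satisfies, on every ball $B$,
\[
 |\{x\in B:|a_0(x)|\le\tau\}|\le C_{d,m}\,|B|\,\big(\tau/\sup\nolimits_B|a_0|\big)^{1/m}.
\]
Since the density of $\mu$ is bounded, we get
\[
 \mu(\Gamma\le\eps)\le\mu(|x|>R)+CR^d(\eps R^K)^{1/m}.
\]
The first term decays faster than any power of $R$. With $R=\eps^{-b}$ and $b>0$ small, we find $\mu(\Gamma\le\eps)\le C\eps^a$. Together with \eqref{eq:tail0} this proves the claim.
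\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:Z} and \ref{lem:verify}, Theorem~\ref{thm:abstract} applies on each of the finitely many components $E_i$. In \eqref{eq:rate} take $\Lambda=t^{1/(2M)}$ for large $t$. The first term becomes $\exp(-\frac12\sqrt t)$, and the second is estimated by Lemma~\ref{lem:tail}. Summing over the components gives \eqref{eq:poly}. If $\cZ=\emptyset$, then $E$ is the only component, and we obtain \eqref{eq:stretched}.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{The stochastic differential equation}

Let $P_t$ be the transition semigroup of \eqref{eq:sde}, killed at the explosion time.

\begin{prop}\label{prop:sde}
Assume (H), (X1) and (X2). Then $P_tf=T_tf$ almost everywhere for every bounded Borel function $f$. If $\cZ=\emptyset$, no solution explodes, and there are $c,\kappa>0$ such that for every compact $S\subset E$,
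\[
 \sup_{x\in S}\|P_t(x,\cdot)-\mu\|_{\mathrm{TV}}\le C_S\exp(-ct^\kappa).
\]
\end{prop}
\begin{proof}
Let $R_\lambda$ be the resolvent of $P_t$, and let $0\le f\in C_c^\infty(E)$. The solution $u_n$ of \eqref{eq:approx} is nonnegative and smooth in $\{\rho_0<n\}$. By It\^o's formula, it dominates the resolvent at $f$ of the diffusion with generator $L+\frac1n(\Delta-\nabla H\cdot\nabla)$, killed on leaving this set. As $n\to\infty$, these diffusions converge in probability to the solution of \eqref{eq:sde}, locally uniformly before its explosion time. By Fatou's lemma,
\[
 \|\lambda R_\lambda f\|\le\liminf_n\|\lambda u_n\|\le\|f\| .
\]
This bound extends to lower semicontinuous $f\ge0$ by monotone convergence, and then to all Borel functions by outer regularity. It\^o's formula gives $R_\lambda(\lambda-L)\varphi=\varphi$ for $\varphi\in C_c^\infty(E)$. By Theorem~\ref{thm:mdiss} it follows that $R_\lambda=(\lambda-\overline L)^{-1}$, and so $P_t=T_t$.

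Let $\cZ=\emptyset$. Then $\partial_t-L$ is hypoelliptic \cite{Hor}, and $P_tf(x)$ is smooth in $(t,x)\in(0,\infty)\times E$ for bounded $f$ \cite{IK}. In particular $P_t1=1$ everywhere. The solutions of $\partial_tu=Lu$ form a closed subspace of $L^2((0,2)\times E;\dd t\,\dd\mu)$ that consists of smooth functions. By the closed graph theorem, $\sup_S|u(1,\cdot)|\le C_S\|u\|_{L^2}$ on this subspace. Apply this to $u(s)=P_{t-1+s}f-\mu(f)$ with $|f|\le1$, and use \eqref{eq:stretched}.
\end{proof}

\subsection{A singular gas with one thermostatted particle}

Consider $N\ge2$ particles in $\R^n$, $n\ge2$, on the connected phase space $E=\{q_i\ne q_j\text{ for }i\ne j\}$, with
\[
 H=\sum_{i}\Big(\tfrac12|p_i|^2+\Phi(q_i)\Big)+\sum_{i<j}V(|q_i-q_j|).
\]
Here $\Phi$ is a Nash function on $\R^n$ that tends to infinity at infinity. The function $V$ is Nash on $(0,\infty)$, bounded below, and satisfies $V(0+)=+\infty$. This includes the Lennard-Jones potential and the Coulomb potential $1/r$. Only the first particle feels friction and noise:
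\begin{equation}\label{eq:gas}
 \dd q_i=p_i\,\dd t,\qquad\dd p_i=-\nabla_{q_i}H\,\dd t+\one_{\{i=1\}}\big(-\gamma p_1\,\dd t+\sqrt{2\gamma}\,\dd B_t\big),\qquad\gamma>0.
\end{equation}

\begin{cor}\label{cor:gas}
For \eqref{eq:gas} we have $\cZ=\emptyset$. Hence \eqref{eq:stretched} holds, and the law of every solution converges to $\mu$ in total variation at a stretched exponential rate.

If moreover $\Phi(q)=\frac12|q|^2$ and $|V'(r)|\le Cr^{-\sigma-1}$ for $r\ge1$, with $\sigma>0$, then
\[
 \sup_{\|f\|_\osc\le1}\Var(T_tf)\ge c\exp\big(-Ct^{2/(\sigma+1)}\big),\qquad t\ge1 .
\]
\end{cor}

For the Lennard-Jones gas $\sigma=6$. So in a harmonic trap the convergence is stretched exponential and not exponential.

\begin{proof}
Conditions (H), (X1) and (X2) hold, with $X_0$ the Hamiltonian vector field. The algebra $\g$ contains the components of $\nabla_{p_1}$, and those of $\nabla_{q_1}=[\nabla_{p_1},X_0]$. Put $v(y)=V(|y|)$. Repeated brackets of $X_0$ with $\nabla_{q_1}$ give, for every multi-index $\alpha\ne0$, a field
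\[
 Y_\alpha=\sum_{j\ge2}(\partial^\alpha\nabla v)(q_1-q_j)\cdot\nabla_{p_j}+b_\alpha(q)\cdot\nabla_{p_1}\in\g .
\]
Fix a point of $E$, and suppose that $(0,\xi_2,\dots,\xi_N)$ is orthogonal to all $Y_\alpha$ at this point. Then all derivatives of positive order of the function
\[
 y\mapsto\sum_{j\ge2}\xi_j\cdot\nabla v(y-q_j)
\]
vanish at $y=q_1$. This function is analytic on the connected set $\R^n\setminus\{q_2,\dots,q_N\}$, so it is constant. But it is unbounded near $q_j$ unless $\xi_j=0$. Hence the $Y_\alpha$ and $\nabla_{p_1}$ span all momentum directions. For a field $Y=b(q)\cdot\nabla_p$, the position part of $[Y,X_0]$ is $b(q)\cdot\nabla_q$. So $\g$ spans the position directions too, and $\cZ=\emptyset$.

For the lower bound we use the angular momentum $\ell=q_N^1p_N^2-q_N^2p_N^1$ of the last particle. Let $f_R=\varphi(\ell-R^2)$, where $\varphi\in C_c^\infty((0,1))$ is not zero and $0\le\varphi\le1$. The trap exerts no torque, so
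\[
 |Lf_R|\le|\varphi'(\ell-R^2)|\sum_{j<N}|V'(|q_N-q_j|)|\,|q_j| .
\]
By Lemma~\ref{lem:domain}, $f_R\in D(\overline L)$. The measure $\mu$ has a bounded density with respect to the standard Gaussian measure $\nu$, and $(V')^2\e^{-V}$ is bounded. Under $\nu$, the vectors
\[
 a=\tfrac1{\sqrt2}(q_N^1+p_N^2,\ q_N^2-p_N^1),\qquad b=\tfrac1{\sqrt2}(q_N^1-p_N^2,\ q_N^2+p_N^1)
\]
are independent standard Gaussians in $\R^2$. Moreover $\ell=\frac12(|a|^2-|b|^2)$ and $(q_N^1,q_N^2)=(a+b)/\sqrt2$. Thus $\ell$ has density $\frac12\e^{-|\ell|}$. Given a positive value of $\ell$, the variable $\frac12|b|^2$ is exponential with parameter $2$.

Consequently, given $\ell\in[R^2,R^2+1]$, we have $|q_N|\ge R/2$ and $|q_j|\le R/4$ for all $j<N$, except with $\nu$-probability at most $C\e^{-cR^2}$. For large $R$ this yields
\[
 \|Lf_R\|^2\le CR^{-2\sigma-2}\e^{-R^2},\qquad\|f_R\|^2\ge c\e^{-R^2},\qquad\mu(f_R)\le C\e^{-R^2}.
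\]
For the middle estimate, restrict $(q_1,\dots,q_{N-1})$ to a fixed compact set without collisions, on which the density is bounded below when $|q_N|\ge R/2$. Since $\|T_tf_R-f_R\|\le t\|Lf_R\|$, we get $\Var(T_tf_R)\ge c\e^{-R^2}$ for $t\le cR^{\sigma+1}$.
\end{proof}

\subsection{Thermostats of rank one}

Let $\Phi$ be a polynomial on $\R^n$ that tends to infinity at infinity, and let $B_t$ be a one-dimensional Brownian motion. The equation of \cite{BG} with the unbounded rank one diffusion matrix $p\otimes p$ is, in It\^o form,
\begin{equation}\label{eq:rank1}
 \dd q=p\,\dd t,\qquad\dd p=\big(-\nabla\Phi(q)+(n+1-|p|^2)p\big)\,\dd t+\sqrt2\,p\,\dd B_t .
\end{equation}
Its energy is $H=\Phi+\frac12|p|^2$. The Nos\'e--Hoover--Langevin thermostat has the energy $H+\frac12\xi^2$ and reads
\begin{equation}\label{eq:nhl}
 \dd q=p\,\dd t,\qquad\dd p=(-\nabla\Phi(q)-\xi p)\,\dd t,\qquad\dd\xi=(|p|^2-n-\gamma\xi)\,\dd t+\sqrt{2\gamma}\,\dd B_t .
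\end{equation}
Leimkuhler, Noorizadeh and Theil \cite{LNT} proved ergodicity of \eqref{eq:nhl} for harmonic $\Phi$ with distinct frequencies, and the computation for linear fields below is of the kind used there. In both models $\cZ\ne\emptyset$, because a particle at rest at a critical point of $\Phi$ never moves.

\begin{cor}
Suppose that $\Phi$ has at least one critical point at which the eigenvalues of the Hessian are distinct and nonzero. Then for \eqref{eq:rank1} and \eqref{eq:nhl} there are $C,\kappa>0$ with
\[
 \Var(T_tf)\le C(1+t)^{-\kappa}\|f\|_\osc^2,\qquad t\ge0,\ f\in L^\infty(\mu).
\]
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main}(b), it suffices to show that $\cZ$ has codimension at least two, since its complement is then connected. Put
\[
 A=p\cdot\nabla_q,\qquad F=\nabla\Phi\cdot\nabla_p,\qquad D=p\cdot\nabla_p .
\]
For \eqref{eq:rank1} we have $X_0=A-F$ and $X_1=D$. Since $[D,A]=A$ and $[D,F]=-F$, the algebra $\g$ is generated by $A,F,D$.

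Move the critical point to the origin and diagonalize the Hessian, with eigenvalues $\lambda_i$. The fields $A$ and $F$ vanish at the origin. Their linear parts are $A$ and $F_0=\sum\lambda_iq_i\partial_{p_i}$, and linear parts of brackets are brackets of linear parts. Repeated brackets of $A$ with $[F_0,A]=\sum\lambda_i(q_i\partial_{q_i}-p_i\partial_{p_i})$ give $\sum\lambda_i^lp_i\partial_{q_i}$ for all $l\ge0$. As the $\lambda_i$ are distinct, we obtain each $p_i\partial_{q_i}$. As they are nonzero, two more brackets with $F_0$ give $q_i\partial_{q_i}-p_i\partial_{p_i}$ and $q_i\partial_{p_i}$.

So the linear parts contain $\mathfrak s=\bigoplus_i\mathfrak{sl}_2(\R)$. This algebra spans $\R^{2n}$ at every point with $(q_i,p_i)\ne0$ for all $i$. At small multiples of such a point $\g$ spans $\R^{2n}$, so $\cZ\ne E$.

Suppose that $\dim\cZ=2n-1$. Near one of its points, $\cZ$ is then a connected analytic hypersurface $S$. Some irreducible factor $P$ of the polynomial $\Gamma$ vanishes on $S$, and every polynomial that vanishes on $S$ is a multiple of $P$. By Lemma~\ref{lem:Z}, every $Y\in\g$ is tangent to $S$. Hence $YP=c_YP$ with a polynomial $c_Y$.

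The case $Y=D$ shows that $P$ is homogeneous in $p$. If its degree in $p$ were zero, then $P(q)$ would divide $AP=p\cdot\nabla P(q)$, and $P$ would be constant. So the degree is positive, and $P(0)=0$. Let $P_0$ be the homogeneous part of $P$ of lowest degree, which is not constant. Comparing the lowest order terms in $YP=c_YP$ shows that the line $\R P_0$ is invariant under $\mathfrak s$. Since $\mathfrak s=[\mathfrak s,\mathfrak s]$, it annihilates $P_0$. Then $P_0$ is constant on an open set, a contradiction.

For \eqref{eq:nhl} we have $X_0=A-F-\xi D+(|p|^2-n)\partial_\xi$ and $X_1=\sqrt\gamma\,\partial_\xi$, and (X2) holds. The algebra $\g$ contains $\partial_\xi$ and $D=-[\partial_\xi,X_0]$. It also contains
\[
 [D,X_0]=A+F+2|p|^2\partial_\xi,\qquad[D,[D,X_0]]=A-F+4|p|^2\partial_\xi .
\]
These fields do not depend on $\xi$. So the degenerate set of \eqref{eq:nhl} is contained in the product of the previous one with $\R$.
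\end{proof}

\subsection{Oscillator networks and partially damped models}

Consider a network of oscillators as in \cite{CEHR}, with polynomial pinning and interaction potentials whose sum tends to infinity at infinity. Let all heat baths have the same temperature. It is shown in \cite{CEHR} that H\"ormander's condition holds everywhere if the baths control the graph and the interactions are non-degenerate (conditions C1 and C2 there). For example, this is the case for a chain of scalar oscillators with a bath at one end and interactions of degree at least two. Theorem~\ref{thm:main}(a) then gives stretched exponential convergence with no relation between the degrees. This includes interactions of different degrees, for which subgeometric convergence is anticipated in a remark of \cite{CEHR}.

The theorem also applies to systems that are not Hamiltonian. Consider the Lorenz-96 model on $\R^d$, $d\ge4$, with cyclic indices and with damping and noise at two sites only:
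\[
 \dd x_j=(x_{j+1}-x_{j-2})x_{j-1}\,\dd t+\one_{\{j\in\{1,2\}\}}\big(-x_j\,\dd t+\sqrt2\,\dd B_t^j\big).
\]
The quadratic field $X_0$ is divergence free and preserves $H=\frac12|x|^2$. Since $[\partial_j,[\partial_{j+1},X_0]]=-\partial_{j+2}$, we have $\cZ=\emptyset$. Hence every solution converges to the standard Gaussian measure at a stretched exponential rate, although $d-2$ of the modes are undamped.

\end{document}
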